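\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BS}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
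\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{On a random perturbation of the hydrostatic Euler and Prandtl systems
and their well-posedness in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth, finite-dimensional transport noise of arbitrarily small amplitude removes the Sobolev ill-posedness of the hydrostatic Euler and Prandtl systems. In the two-dimensional hydrostatic Euler system we perturb the advecting field so that circulation is conserved, and we work with the vorticity. If the vertical shears of the noise fields have no common zero, the system is locally well posed for every initial vorticity in $H^s$, $s\ge4$, with no convexity assumption. It is also the limit of the Euler system in a thin channel, at a quadratic rate. One Brownian motion suffices, and enstrophy is conserved exactly. For the Prandtl system in two and three dimensions, with constant outer flow and a nondegenerate shear noise, we prove local well-posedness for data of finite regularity, with no monotonicity assumption.

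\bigskip
MSC Classification Numbers: 60H50, 60H15, 35Q35, 76B03, 76D10.

Key words: Regularization by noise, Lie transport, hydrostatic Euler system, Prandtl system.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General motivation}

This paper studies the effect of transport noise on the two classical models of a fluid in a thin layer. The first is the hydrostatic Euler system, also known as the homogeneous inviscid primitive equations. In the channel $D=\T\times(0,1)$, where $\T=\R/2\pi\Z$, it reads
\begin{equation}\label{eq:HE}
\partial_tu+u\partial_xu+v\partial_yu+\partial_xp=0,\qquad \partial_yp=0,\qquad
\partial_xu+\partial_yv=0,\qquad v|_{y=0,1}=0 .
\end{equation}
The second is the Prandtl system for the boundary layer beneath a constant outer flow $U_\infty\in\R^d$. It is posed on $\T^d\times(0,\infty)$ with $d\in\{1,2\}$:
\begin{equation}\label{eq:Pr}
\begin{gathered}
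\partial_tu+(u\cdot\nabla_x)u+v\partial_yu=\partial_y^2u,\qquad \Div_xu+\partial_yv=0,\\
(u,v)|_{y=0}=0,\qquad \lim_{y\to\infty}u=U_\infty .
\end{gathered}
\end{equation}

In both systems $v$ is recovered from incompressibility, which costs one horizontal derivative. Near suitable shear flows, a perturbation of horizontal frequency $k$ grows like $e^{c|k|t}$ in \eqref{eq:HE} and like $e^{c\sqrt{|k|}t}$ in \eqref{eq:Pr}; see \cite{Ren09,GVD10}. Both systems are ill-posed in Sobolev spaces of any order, on arbitrarily short time intervals \cite{HKN16,GN11}. For the same reason, \eqref{eq:HE} can fail to approximate the Euler system from which it is derived \cite{Gre99}.

A central question of stochastic fluid dynamics is whether physically meaningful noise can make an ill-posed equation well posed \cite{FGP10,Fla11}. Smooth transport noise looks like a poor candidate. It only composes the solution with a random diffeomorphism, so it leaves Sobolev regularity unchanged. We prove that it nevertheless restores well-posedness for both \eqref{eq:HE} and \eqref{eq:Pr}. The instabilities of these systems live in a thin region of frequency space, and a random shear moves frequencies through that region quickly.

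\subsection{Derivation of the equations}\label{s:derivation}

The discussion in this subsection is formal and is not used in the proofs.

We start from the idea of Hofmanov\'a, Leahy and Nilssen \cite{HLN21}, whose model goes back to Holm \cite{Hol15}. They write the momentum equation for the velocity one-form and perturb only the field that advects it. Since the exterior derivative commutes with Lie derivatives, the vorticity is then purely transported in two dimensions. The noise does not interact with the pressure, and it conserves enstrophy.

Consider an ideal fluid in a channel of height $\eps$. Rescale the height to one, and rescale the noise fields in the same way as the velocity $U=(u,v)$. The metric becomes $dx^2+\eps^2dy^2$, so that $U^\flat=u\,dx+\eps^2v\,dy$. The perturbed Euler system is
\begin{equation}\label{eq:cov}
\partial_tU^\flat+\cL_{U+\sum_j\sigma_j\dot W^j}U^\flat=-\mathbf d\tilde p,\qquad \Div U=0,\qquad v|_{y=0,1}=0 .
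\end{equation}
Here $\sigma_j=(\sigma_j^1,\sigma_j^2)$, $1\le j\le K$, are smooth divergence-free fields tangent to the walls. The $W^j$ are independent Brownian motions, and integration is in the sense of Stratonovich. For $\eps=0$ we obtain the following perturbation of \eqref{eq:HE}:
\begin{equation}\label{eq:SHE}
\begin{aligned}
\partial_tu+U\cdot\nabla u+\partial_xp+\sum_j(\sigma_j\cdot\nabla u+u\,\partial_x\sigma_j^1)\dot W^j&=0,\\
\partial_yp+\sum_ju\,\partial_y\sigma_j^1\,\dot W^j&=0 .
\end{aligned}
\end{equation}
For every $\eps\ge0$, the vorticity $\xi=\partial_yu-\eps^2\partial_xv$ is transported by $U+\sum_j\sigma_j\dot W^j$.

To see why this helps, take $\eps=0$ and the single field $\sigma=(y,0)$. A mode of $\xi$ with frequency $(k,l)$ creates a vertical velocity of relative size $|k|/(1+l^2)$. The noise replaces $l$ by $l-kW_t$. If $\ell_t^a$ is the local time of $W$, then
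\begin{equation}\label{eq:heur}
\int_0^t\frac{|k|\,dt'}{1+(l-kW_{t'})^2}\le\pi\sup_a\ell_t^a .
\end{equation}
The right-hand side does not depend on $(k,l)$ and tends to zero with $t$. Thus time averaging recovers the derivative that was lost, with a small constant.

In the Prandtl system the pressure is prescribed, so there is no need to take a curl. We perturb the field that advects the components of $u$:
\begin{equation}\label{eq:SPr}
\partial_tu+\Big(u+\sum_j\sigma_j(y)\dot W^j\Big)\cdot\nabla_xu+v\partial_yu=\partial_y^2u .
\end{equation}
This noise is of the energy-conserving type of \cite{HLN19}. It does not conserve circulation.

\subsection{Related literature and main contributions}

System \eqref{eq:HE} is locally well posed for analytic data \cite{KTVZ11}. In finite regularity, well-posedness and the limit $\eps\to0$ were established under Rayleigh's convexity condition $\partial_y^2u\neq0$ in \cite{Bre99,Gre99,Bre03,MW12}. The two-dimensional Prandtl system is well posed in finite regularity for monotone data \cite{OS99,AWXY15,MW15}. In three dimensions even monotone shear flows can be linearly ill-posed \cite{LWY16}. Without structural assumptions, well-posedness holds in the Gevrey class of order two \cite{DGV19,LMY22}.

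The closest stochastic results are due to Hu, Lin and Liu. The inviscid primitive equations with multiplicative noise were solved for analytic data in \cite{HL23a} and under Rayleigh's condition in \cite{HL23b}. The question of regularization by noise for these equations was taken up in \cite{HLL24}, where a non-conservative random diffusion gives well-posedness in certain Gevrey classes. With transport noise, the Sobolev results that we know rely on a viscosity or fractional dissipation that acts in the horizontal variables \cite{AHHS24,HLL25}.

For other fluid equations, transport noise has been shown to regularize in two main regimes. Strong noise on high modes prevents blow-up with high probability in equations that are already locally well posed \cite{FL21,Agr26,ABL26}. Noise that is rough in space gives anomalous regularity and uniqueness of weak solutions \cite{CM23,GLP26}. Our noise is fixed, smooth, finite-dimensional and as weak as one likes. We prove the following.
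\begin{itemize}
\item System \eqref{eq:SHE} is locally well posed for every initial vorticity in $H^s$, $s\ge4$ (Theorems \ref{thm:exist} and \ref{thm:stab}). This is the regularity of \cite{MW12}, without the convexity assumption.
\item The hydrostatic limit holds for all such data (Theorem \ref{thm:stab} and Corollary \ref{cor:limit}).
\item System \eqref{eq:SPr} is locally well posed in two and three dimensions for all data in a weighted Sobolev space (Theorem \ref{thm:Pr}).
\end{itemize}
To our knowledge, these are the first fluid equations that are ill-posed in every Sobolev space and are shown to become well posed under smooth transport noise. The results are local in time, and we do not treat the three-dimensional or stratified hydrostatic system. Unlike \cite{HLN21}, we use It\^o calculus. A result for all rough drivers is impossible, because the zero path is one of them.

The main tool is a quadratic form that lies between the enstrophy and twice the enstrophy. Its symbol has a rounded corner of slope $\Lambda$ along the unstable frequencies. It\^o's formula turns this corner into a coercive term proportional to $\Lambda$, and we are free to choose $\Lambda$ as large as the solution requires.

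Several earlier ideas enter. The bound \eqref{eq:heur} is a form of the stochastic averaging lemma of \cite{LPS13}. Averaging was used to compensate a loss of derivatives in singular Vlasov equations in \cite{HKR16}. Bounded multipliers that absorb transient growth are standard near Couette flow \cite{BGM17}. Our use of the second-order It\^o term is in the spirit of the It\^o--Tanaka trick of \cite{FGP10} and of the negative Sobolev norm computation of \cite{CM23}. The functional for the Prandtl system is of hypocoercive type \cite{Vil09}. The limit procedure follows \cite{BS75,GHV14}, and the truncated fixed point argument is of the kind used in \cite{AV22}.

Section \ref{s:prelim} fixes notation, and Section \ref{s:main} states the results. The modified enstrophy is constructed in Section \ref{s:apriori}. Sections \ref{s:uniq} and \ref{s:exist} prove uniqueness, stability and existence for the hydrostatic system. Section \ref{s:Pr} treats the Prandtl system and can be read independently. The appendix provides smooth solutions for $\eps>0$.

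\section{Preliminaries}\label{s:prelim}

\subsection{Sobolev spaces and vector calculus}

For an integer $m\ge0$ let $H^m=H^m(D)$, with $|f|_m^2=\sum_{|\alpha|\le m}|\partial^\alpha f|_{L^2}^2$. The $L^2$ scalar product is $(\cdot,\cdot)$, and $\jb z=(1+|z|^2)^{1/2}$. We call a vector field on $\bar D$ \emph{admissible} if it is divergence-free and tangent to both walls. Such a field equals $\nabla^\perp H=(\partial_yH,-\partial_xH)$ for a function $H$ that is constant on each wall.

Let $\eps\in[0,1]$ and $\xi=\sum_k\xi_k(y)e^{ikx}$. We define $\psi=G_\eps\xi$ by
\[
\psi_k''-\eps^2k^2\psi_k=\xi_k,\qquad
\begin{cases}\psi_k(0)=\psi_k(1)=0&\text{if }k\ne0,\\ \psi_k(0)=\psi_k'(0)=0&\text{if }k=0.\end{cases}
\]
The Biot--Savart operator is $\BS_\eps=\nabla^\perp G_\eps$, and its vertical component is $V_\eps=-\partial_xG_\eps$. Every admissible field $U=(u,v)$ satisfies
\begin{equation}\label{eq:BS}
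U=(\Gamma,0)+\BS_\eps\xi,\qquad\text{where}\quad \xi=\partial_yu-\eps^2\partial_xv,\quad \Gamma=\frac1{2\pi}\int_\T u(x,0)\,dx .
\end{equation}

\begin{lemma}\label{lem:BS}
Uniformly in $\eps,\eps'\in[0,1]$,
\[
|G_\eps\xi|_m+|\partial_yG_\eps\xi|_m\lesssim|\xi|_m,\qquad
|(\BS_\eps-\BS_{\eps'})\xi|_m\lesssim|\eps^2-\eps'^2|\,|\xi|_{m+3}.
\]
\end{lemma}

\begin{proof}
The mode $k=0$ is explicit. For $k\neq0$, testing with $\psi_k$ gives $|\psi_k|_{H^1}+\eps^2k^2|\psi_k|_{L^2}\lesssim|\xi_k|_{L^2}$, and hence $|\psi_k|_{H^2}\lesssim|\xi_k|_{L^2}$. The first bound follows by induction from $\partial_y^{n+2}\psi_k=\partial_y^n\xi_k+\eps^2k^2\partial_y^n\psi_k$. The second follows from the first and the identity $G_\eps-G_{\eps'}=(\eps'^2-\eps^2)G_\eps\partial_x^2G_{\eps'}$.
\end{proof}

As observed in \cite{MW12}, only one term in the $H^m$ estimate loses a derivative.

\begin{lemma}\label{lem:prod}
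Let $m\ge4$ and $|\alpha|\le m$. For smooth $\theta$ and $\zeta$,
\[
\partial^\alpha(\BS_\eps\theta\cdot\nabla\zeta)=\BS_\eps\theta\cdot\nabla\partial^\alpha\zeta
+\mathbf 1_{\alpha=(m,0)}\,\partial_y\zeta\;V_\eps\partial_x^m\theta+R_\alpha,
\]
where $|R_\alpha|_0\lesssim|\theta|_4|\zeta|_m+|\theta|_m|\zeta|_4$ uniformly in $\eps\in[0,1]$.
\end{lemma}

\begin{proof}
Let $\psi=G_\eps\theta$. We use Lemma \ref{lem:BS}, the embedding $H^2\subset L^\infty$, and Moser's inequality
\[
|\partial^\beta F_1\,\partial^{\beta'}F_2|_0\lesssim|F_1|_{L^\infty}|F_2|_n+|F_1|_n|F_2|_{L^\infty},\qquad|\beta|+|\beta'|\le n .
\]
For the terms $\partial^\beta\partial_y\psi\,\partial^{\alpha-\beta}\partial_x\zeta$ with $\beta\ne0$, take $F_1=\nabla\partial_y\psi$, $F_2=\partial_x\zeta$ and $n=m-1$. For the terms $\partial^\beta\partial_x\psi\,\partial^{\alpha-\beta}\partial_y\zeta$ with $\beta\ne0,\alpha$, take $F_1=\nabla\partial_x\psi$, $F_2=\nabla\partial_y\zeta$ and $n=m-2$. There remains $\partial^\alpha\partial_x\psi\,\partial_y\zeta$. If $\alpha\ne(m,0)$, then either $|\alpha|<m$ or $\partial^\alpha$ contains a vertical derivative. In both cases $|\partial^\alpha\partial_x\psi|_0\lesssim|\theta|_m$.
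\end{proof}

\subsection{Extension to the torus}\label{s:ext}

We regard $\bar D$ as a subset of $\T^2$. \emph{Coefficients} are extended to $\T^2$ by a fixed linear operator that is bounded on every $H^m$. Admissible fields are extended through their stream functions, so they remain divergence-free. \emph{Unknowns} and source terms are extended by zero.

Let $f\in H^1(D)$ and let $b\in H^3$ be admissible. Since $b$ is tangent to the walls, the distribution $b\cdot\nabla f=\Div(bf)$ on $\T^2$ is the extension by zero of $b\cdot\nabla f\in L^2(D)$. By Friedrichs' commutator lemma, the mollifications $f^n\in C^\infty(\T^2)$ of $f$ therefore satisfy
\begin{equation}\label{eq:Fried}
f^n\to f,\qquad b\cdot\nabla f^n\to b\cdot\nabla f\qquad\text{in }L^2(\T^2).
\end{equation}

\subsection{Stochastic setting}

We fix independent Brownian motions $W^1,\dots,W^K$ on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. For a time-independent linear operator $\cG$, the expression $\cG f\circ dW^j$ on the left-hand side of an equation for $df$ stands for $\cG f\,dW^j-\frac12\cG^2f\,dt$. All processes are progressively measurable.

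\section{Formulation of the problem and the main results}\label{s:main}

For the hydrostatic system, let $\sigma_1,\dots,\sigma_K\in C^\infty(\bar D;\R^2)$ be admissible and put $L_j=\sigma_j\cdot\nabla$. Our only assumption on the noise is
\begin{equation}\label{eq:ND}
\sum_{j=1}^K(\partial_y\sigma_j^1)^2>0\quad\text{on }\bar D .
\end{equation}
It holds for $K=1$ and $\sigma_1=(ay,0)$ with any $a\ne0$. We fix an integer $s\ge4$.

\subsection{Vorticity formulation}

A \emph{datum} is a deterministic triple $(\xi_0,\Gamma,\eps)\in H^s\times\R\times[0,1]$. We consider
\begin{equation}\label{eq:vort}
d\xi+U\cdot\nabla\xi\,dt+\sum_jL_j\xi\circ dW^j=0,\qquad U=(\Gamma,0)+\BS_\eps\xi,\qquad\xi|_{t=0}=\xi_0 .
\end{equation}

\begin{definition}
A \emph{maximal solution} of \eqref{eq:vort} consists of a stopping time $\tau^*>0$ and a continuous adapted $H^s$-valued process $\xi$ on $[0,\tau^*)$ such that $\limsup_{t\uparrow\tau^*}|\xi_t|_s=\infty$ on $\{\tau^*<\infty\}$. We require that \eqref{eq:vort} holds in $L^2$, in integral form, on $[0,T\wedge\tau_R(\xi)]$ for all $R,T>0$. Here
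\[
\tau_R(\xi)=\inf\{t<\tau^*:|\xi_t|_s\ge R\},\qquad\inf\emptyset=\infty .
\]
\end{definition}

As emphasized in \cite{HLN21}, the vorticity does not determine the mean velocity, and the noise does not conserve that mean. In a channel, Kelvin's theorem supplies the missing information. We say that $U$ solves \eqref{eq:cov} if the one-form
\[
\beta_t=U_t^\flat-U_0^\flat+\int_0^t\Big(\cL_UU^\flat-\frac12\sum_j\cL_{\sigma_j}^2U^\flat\Big)dt'+\sum_j\int_0^t\cL_{\sigma_j}U^\flat\,dW^j
\]
is exact for all $t$.

\begin{lemma}\label{lem:equiv}
Let $U$ be a continuous adapted process of admissible fields whose vorticity is continuous in $H^s$. Then $U$ solves \eqref{eq:cov} if and only if the circulation $\Gamma$ in \eqref{eq:BS} is constant and $\xi$ solves \eqref{eq:vort}.
\end{lemma}

\begin{proof}
We have $\mathbf dU^\flat=-\xi\,dx\wedge dy$, and $\mathbf d$ commutes with Lie derivatives. So $\beta_t$ is closed if and only if $\xi$ satisfies the transport equation in \eqref{eq:vort}. A closed form on $D$ is exact if and only if its integral over $\{y=0\}$ vanishes. By Cartan's formula, the Lie derivative of any one-form along an admissible field has zero integral over this circle. Hence the integral of $\beta_t$ equals $2\pi(\Gamma_t-\Gamma_0)$.
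\end{proof}

\subsection{Main results}

\subsubsection{Existence and uniqueness}

\begin{theorem}\label{thm:exist}
Assume \eqref{eq:ND}. For every datum, including those with $\eps=0$, equation \eqref{eq:vort} has a unique maximal solution. For each $\varrho>0$ there is $c>0$, depending only on $\varrho$, $s$ and $\sigma$, such that
\begin{equation}\label{eq:life}
\PP\big(\tau_{3\varrho}(\xi)\le t\big)\le e^{-c/t},\qquad0<t\le c,
\end{equation}
whenever $|\xi_0|_s+|\Gamma|\le\varrho$ and $\eps\in[0,1]$.
\end{theorem}

Uniqueness is proved in Section \ref{s:uniq} and existence in Section \ref{s:exist}.

\begin{remark}
It\^o's formula gives $|\xi_t|_0=|\xi_0|_0$, so the noise dissipates no enstrophy. Some shear in the noise is necessary. If all $\partial_y\sigma_j^1$ vanish identically, then $\sigma_j=(c_j,0)$ with constants $c_j$. A random translation then turns \eqref{eq:SHE} into \eqref{eq:HE}.
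\end{remark}

\subsubsection{Stability and the hydrostatic limit}

\begin{theorem}\label{thm:stab}
Assume \eqref{eq:ND}. Let $\xi$ be the maximal solution with datum $(\xi_0,\Gamma,\eps)$, let $R>|\xi_0|_s+|\Gamma|$ and let $T>0$.
\begin{enumerate}
\item[(i)] Let $p\ge2$, and let $\xi'$ be the maximal solution with datum $(\xi_0',\Gamma',\eps')$, where $|\xi_0'|_s+|\Gamma'|<R$. Then
\[
\E\sup_{t\le T\wedge\tau_R(\xi)\wedge\tau_R(\xi')}|\xi_t-\xi_t'|_0^p
\le C\big(|\xi_0-\xi_0'|_0+|\Gamma-\Gamma'|+|\eps^2-\eps'^2|\big)^p,
\]
where $C$ depends only on $p,R,T$ and $\sigma$.
\item[(ii)] Let $\xi^n$ be maximal solutions whose data converge to $(\xi_0,\Gamma,\eps)$. Then, for every $\eta>0$,
\[
\PP\Big(\tau_{R+1}(\xi^n)>T\wedge\tau_R(\xi)\ \text{ and }\sup_{t\le T\wedge\tau_R(\xi)}|\xi^n_t-\xi_t|_s\le\eta\Big)\to1 .
\]
\end{enumerate}
\end{theorem}

For comparison, the deterministic solution map is not even H\"older continuous from $H^s$ to $L^2$ near certain shear flows \cite{HKN16}.

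\begin{corollary}\label{cor:limit}
Assume \eqref{eq:ND}, and let $U_0\in H^{s+1}$ be admissible. For $\eps\in[0,1]$, let $U^\eps$ solve \eqref{eq:cov} with initial velocity $U_0$, and let $\xi^\eps$ be its vorticity. Fix $R,T>0$ and put $I=[0,T\wedge\tau_R(\xi^0)]$. As $\eps\to0$, the solution $U^\eps$ exists on $I$ with probability tending to one, and
\[
\sup_{t\in I}\big(|\xi^\eps_t-\xi^0_t|_s+|U^\eps_t-U^0_t|_{s-1}\big)\to0,\qquad
\sup_{t\in I}|\xi^\eps_t-\xi^0_t|_0=O(\eps^2)
\]
in probability.
\end{corollary}

\subsubsection{The Prandtl system}

Here $d\in\{1,2\}$, and the fields $\sigma_j:[0,\infty)\to\R^d$ are bounded, with two bounded continuous derivatives. We assume that, for some $\gamma>0$,
\begin{equation}\label{eq:NDP}
\sum_j\big(k\cdot\sigma_j'(y)\big)^2\ge\gamma|k|^2,\qquad k\in\R^d,\ y\ge0 .
\end{equation}
An example is given by the $2d$ fields $a\sin y\,\mathbf e_i$ and $a(1-\cos y)\,\mathbf e_i$, with any $a\ne0$.

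Write $\|w\|_\mu^2=\int_0^\infty(1+y)^2|w(\cdot,y)|^2_{H^\mu(\T^d)}\,dy$. We fix a real number $\mu>d/2$ and define Hilbert spaces $X_2\subset X_1\subset X_0$ of $\R^d$-valued functions by
\[
\|w\|_{X_0}=\|w\|_\mu,\qquad\|w\|_{X_1}^2=\|w\|_{\mu+1/2}^2+\|\partial_yw\|_\mu^2,
\]
\[
\|w\|_{X_2}^2=\|w\|_{\mu+1}^2+\|\partial_yw\|_\mu^2+\|\partial_y^2w\|_\mu^2 .
\]
Elements of $X_1$ and $X_2$ are required to vanish at $y=0$. Put $\bar u=(1-e^{-y})U_\infty$ and $u=\bar u+w$. Then \eqref{eq:SPr}, with the side conditions of \eqref{eq:Pr}, becomes
\begin{equation}\label{eq:w}
dw+\big(B(\bar u+w,w)-\partial_y^2w\big)dt+\sum_j\sigma_j\cdot\nabla_xw\circ dW^j=\bar u''\,dt,
\end{equation}
where
\[
B(u,w)=(u\cdot\nabla_x)w+v[w]\,\partial_yu,\qquad v[w]=-\int_0^y\Div_xw\,dy' .
\]
A \emph{local solution} $(w,\tau)$ consists of a bounded stopping time and an adapted process with paths in $C([0,\tau];X_1)\cap L^2(0,\tau;X_2)$, such that every horizontal Fourier mode of \eqref{eq:w} holds on $[0,\tau]$.

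\begin{theorem}\label{thm:Pr}
Assume \eqref{eq:NDP}, and let $U_\infty\in\R^d$ and $w_0\in X_1$.
\begin{enumerate}
\item[(i)] There is a local solution $(w,\tau)$ of \eqref{eq:w} starting from $w_0$, with $\tau>0$ almost surely.
\item[(ii)] Any two local solutions starting from $w_0$ agree on their common time interval.
\item[(iii)] The time $\tau$ in (i) can be chosen so that the following holds. If $w_0^n\to w_0$ in $X_1$, there are local solutions $(w^n,\tau^n)$ starting from $w_0^n$ such that $\PP(\tau^n\ge\tau)\to1$ and, for large $n$,
\[
\E\sup_{t\le\tau\wedge\tau^n}\|w^n_t-w_t\|_{X_1}^2\le C\|w_0^n-w_0\|_{X_1}^2 .
\]
\end{enumerate}
\end{theorem}

The proof is given in Section \ref{s:Pr}.

\section{A priori estimates}\label{s:apriori}

Throughout Sections \ref{s:apriori}--\ref{s:exist} we assume \eqref{eq:ND} and use the extensions of Section \ref{s:ext}.

\subsection{A modified enstrophy}

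Let $r\ge1$ and $\Lambda\ge1$. The first parameter will depend only on the noise, and the second also on the size of the solution. For $z=(k,l)\in\R^2$ put
\[
\phi(l)=\int_0^l\arctan\frac{l'}r\,dl',\qquad\varpi(l)=\phi''(l)=\frac r{r^2+l^2},
\]
\begin{equation}\label{eq:M}
g(z)=\jb z\,\varpi(l),\qquad M(z)=1+\exp\Big(-\Lambda\frac{\phi(l)}{\jb z}\Big).
\end{equation}
The letters $g$ and $M$ also denote the corresponding Fourier multipliers on $\T^2$. We set
\[
Q(f)=(Mf,f),\qquad\|f\|_+^2=(gf,f),\qquad\|f\|_-^2=(g^{-1}f,f).
\]
In this section $|\cdot|_0$ is the norm of $L^2(\T^2)$. For every $r$ and $\Lambda$,
\begin{equation}\label{eq:equivQ}
|f|_0^2\le Q(f)\le2|f|_0^2 .
\end{equation}

We first record some bounds on the symbols, all with absolute constants. Clearly
\[
0\le\phi\le\tfrac\pi2|l|,\qquad|\phi'|\le\tfrac\pi2,\qquad\jb l\varpi\le1,\qquad|\varpi'|\le\varpi/r .
\]
Hence $g\le1+|k|$ and $|\nabla g|\le1+g/r$. If $|z-z'|\le h$ and $h\ge1$, Peetre's inequality gives
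\begin{equation}\label{eq:g}
g(z')\lesssim h^3g(z),\qquad|g(z')-g(z)|\lesssim h^4\big(1+g(z)/r\big).
\end{equation}
The function $\tilde\phi=\phi(l)/\jb z$ satisfies
\[
|\nabla\tilde\phi|\lesssim\jb z^{-1},\qquad\jb z^2\nabla^2\tilde\phi=g\,\mathbf e_2\otimes\mathbf e_2+O(1),\qquad
(1-e^{-\Lambda\tilde\phi})g\le\Lambda\phi\varpi\lesssim\Lambda .
\]
It follows that
\begin{equation}\label{eq:DM}
|\nabla M(z)|\lesssim\Lambda\jb z^{-1},\qquad\jb z^2\nabla^2M(z)=-\Lambda g(z)\,\mathbf e_2\otimes\mathbf e_2+O(\Lambda^2).
\end{equation}
Using the gradient bound when $|q|\le|z|/2$, and $1\le M\le2$ otherwise, we get
\begin{equation}\label{eq:diffM}
|z|\,|M(z+q)-M(z)|\lesssim\Lambda|q| .
\end{equation}

For $z\in\Z^2$ let $e_z=e^{i(kx+ly)}$. We expand vector fields as $b=\sum_qb_qe_q$.

\begin{lemma}\label{lem:comm1}
If $b\in H^3(\T^2)$ is divergence-free, then $[M,b\cdot\nabla]$ is a bounded symmetric operator on $L^2(\T^2)$, of norm at most $C\Lambda|b|_{H^3}$.
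\end{lemma}

\begin{proof}
The commutator maps $e_z$ to $i\sum_q(b_q\cdot z)(M(z+q)-M(z))e_{z+q}$. By \eqref{eq:diffM} its norm is $\lesssim\Lambda\sum_q|q||b_q|\lesssim\Lambda|b|_{H^3}$. It is symmetric because $b\cdot\nabla$ is skew-symmetric.
\end{proof}

The regularizing effect comes from the double commutator.

\begin{lemma}\label{lem:comm2}
There are $r\ge1$, $\gamma_0>0$, $C<\infty$ and a neighbourhood $D'$ of $\bar D$ in $\T^2$, depending only on $\sigma$, such that
\[
\sum_j\big([[M,L_j],L_j]f,f\big)\le-\gamma_0\Lambda\|f\|_+^2+C\Lambda^2|f|_0^2
\]
for all $\Lambda\ge1$ and all $f\in C^\infty(\T^2)$ supported in $D'$.
\end{lemma}

\begin{proof}
Put $E(z)=\Lambda g(z)/r+\Lambda^2$. We call an operator $S$ \emph{negligible} if $Se_z=\sum_nS(n,z)e_{z+n}$ with $|S(n,z)|\le c_nE(z)$, where $(c_n)_{n\in\Z^2}$ decreases rapidly and does not depend on $r$ or $\Lambda$. By \eqref{eq:g} we have $g(z)\lesssim\jb n^{3/2}g(z)^{1/2}g(z+n)^{1/2}$. The Cauchy--Schwarz inequality in $z$ therefore shows that a negligible operator satisfies
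\begin{equation}\label{eq:negl}
|(Sf,f)|\le C\big(\Lambda r^{-1}\|f\|_+^2+\Lambda^2|f|_0^2\big),
\end{equation}
with $C$ independent of $r$ and $\Lambda$.

Let $b=\sigma_j$ and $L=L_j$. Since $[[M,L],L]=ML^2-2LML+L^2M$,
\[
[[M,L],L]e_z=-\sum_{p,q}\big(b_p\cdot(z+q)\big)(b_q\cdot z)\big[M(z+p+q)-2M(z+q)+M(z)\big]e_{z+p+q}.
\]
The part containing $b_p\cdot q$ is negligible by \eqref{eq:diffM}. In the remaining part we symmetrize in $p$ and $q$. This replaces the square bracket by
\[
\Delta=M(z+p+q)-M(z+p)-M(z+q)+M(z)=\int_0^1\!\!\int_0^1\nabla^2M(z')(p,q)\,dt_1dt_2,
\]
where $z'=z+t_1p+t_2q$. Let $h=1+|p|+|q|$. We have $|\jb z^2-\jb{z'}^2|\lesssim h^2\jb{z'}$ and $|\nabla^2M(z')|\lesssim\Lambda^2\jb{z'}^{-1}$. Together with \eqref{eq:g} and \eqref{eq:DM}, these bounds give
\[
\jb z^2\Delta=-\Lambda p_2q_2\,g(z)+O\big(h^6E(z)\big).
\]
Moreover,
\[
\frac{(b_p\cdot z)(b_q\cdot z)}{\jb z^2}=b_p^1b_q^1+O\Big(|b_p||b_q|\frac{\jb l}{\jb z}\Big),\qquad\frac{\jb l}{\jb z}\,g(z)\le1 .
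\]
Now $\sum_{p,q}p_2q_2b_p^1b_q^1e_{p+q}=-(\partial_yb^1)^2$, and the coefficients $b_p$ decrease rapidly. With $\Sigma=\sum_j(\partial_y\sigma_j^1)^2$, regarded as a multiplication operator, we conclude that
\[
\sum_j[[M,L_j],L_j]+\Lambda\,\Sigma\,g\quad\text{is negligible.}
\]

By \eqref{eq:ND} there is a smooth function $\tilde\Sigma\ge2\gamma_0>0$ on $\T^2$ that equals $\Sigma$ on a neighbourhood $D'$ of $\bar D$. If $f$ is supported in $D'$, then $(\Sigma gf,f)=(\tilde\Sigma gf,f)$. The operator $\Lambda(\tilde\Sigma g-g^{1/2}\tilde\Sigma g^{1/2})$ is negligible by \eqref{eq:g}, because
\[
|g(z)-g(z)^{1/2}g(z+n)^{1/2}|\le|g(z)-g(z+n)| .
\]
Finally, $(g^{1/2}\tilde\Sigma g^{1/2}f,f)\ge2\gamma_0\|f\|_+^2$. By \eqref{eq:negl}, the sum in the statement is at most
\[
-(2\gamma_0-C/r)\Lambda\|f\|_+^2+C\Lambda^2|f|_0^2 .
\]
It remains to choose $r\ge C/\gamma_0$.
\end{proof}

From now on $r$ is fixed. The next lemma shows that the coercive term controls the vertical velocity.

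\begin{lemma}\label{lem:bad}
There is $C_1$, independent of $\Lambda$ and of $\eps\in[0,1]$, such that
\[
|(Mf,a\,V_\eps\tilde f)|\le C_1|a|_3\,\|f\|_+\|\tilde f\|_+,\qquad a\in H^3(D),\quad f,\tilde f\in H^1(D).
\]
\end{lemma}

\begin{proof}
Let $\psi=G_\eps\tilde f$ and $k\ne0$. The function $\psi_k$ vanishes at both walls, so its extension by zero belongs to $H^1(\T)$. Testing its equation with $\psi_k$ and using Poincar\'e's inequality gives $|\psi_k|_{H^1(\T)}\lesssim|\tilde f_k|_{H^{-1}(\T)}$. Since $g(z)\ge|k|/(r\jb l^2)$,
\[
\|V_\eps\tilde f\|_-^2\lesssim r\sum_{k\ne0}|k|\,|\psi_k|^2_{H^1(\T)}
\lesssim r\sum_{k\ne0}|k|\,|\tilde f_k|^2_{H^{-1}(\T)}\lesssim r^2\|\tilde f\|_+^2 .
\]
By \eqref{eq:g}, multiplication by $a$ is bounded for $\|\cdot\|_-$, with norm $\lesssim\sum_q\jb q^{3/2}|a_q|\lesssim|a|_3$. The claim follows by duality, since $\|Mf\|_+\le2\|f\|_+$.
\end{proof}

\subsection{The linear estimate}

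Let $C_j\in C^\infty(\bar D;\R^{N\times N})$ and $\cG_j=L_j+C_j$. We consider the system
\begin{equation}\label{eq:lin}
df+\big(b\cdot\nabla f+a\,V_\eps f\big)dt+\sum_j\cG_jf\circ dW^j=F\,dt,
\end{equation}
where $b=\nabla^\perp H$ is admissible, $a$ is matrix-valued, and $V_\eps$ acts componentwise.

\begin{proposition}\label{prop:lin}
Let $\tau\le T$ be a stopping time. Let $f$ be continuous in $H^2(D;\R^N)$ and solve \eqref{eq:lin} on $[0,\tau]$, with deterministic $f_0$. Assume that on this interval
\[
|H|_4+|a|_3\le R,\qquad|F|_0\le R|f|_0+\beta
\]
for a nonnegative process $\beta$. Then, for every $p\ge2$,
\begin{equation}\label{eq:mom}
\E\sup_{t\le\tau}|f_t|_0^p\le C\Big(|f_0|_0^p+\E\int_0^\tau\beta_t^p\,dt\Big).
\end{equation}
If $\beta=0$, $\varrho>0$ and $|f_0|_0\le\varrho$, then
\begin{equation}\label{eq:tail}
\PP\Big(\sup_{t'\le t\wedge\tau}|f_{t'}|_0\ge2\varrho\Big)\le e^{-c/t},\qquad0<t\le c .
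\end{equation}
The positive constants $C$ and $c$ depend only on $p,R,T$ and the operators $\cG_j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:comm1}, the operator $P_j=[M,L_j]+MC_j+C_j^TM$ is bounded and symmetric. For smooth functions on $\T^2$ we have
\begin{equation}\label{eq:id}
(M\cG_jf,\tilde f)+(Mf,\cG_j\tilde f)=(P_jf,\tilde f),\qquad2(Mf,b\cdot\nabla f)=([M,b\cdot\nabla]f,f).
\end{equation}
Also, $2(P_jf,\cG_jf)=([P_j,L_j]f,f)+2(P_jf,C_jf)$. The difference $[P_j,L_j]-[[M,L_j],L_j]$ is bounded on $L^2$, because $[M,L_j]$ and $[C_j,L_j]$ are. For smooth $f$ supported in $D'$, Lemma \ref{lem:comm2} thus gives
\begin{equation}\label{eq:coerc}
\sum_j(P_jf,\cG_jf)\le-\tfrac12\gamma_0\Lambda\|f\|_+^2+C_\Lambda|f|_0^2 .
\end{equation}
By \eqref{eq:Fried} and Fatou's lemma, \eqref{eq:id} and \eqref{eq:coerc} remain true for $f,\tilde f\in H^1(D)$ extended by zero.

We apply It\^o's formula to the bounded quadratic form $Q$ on $L^2$, and use \eqref{eq:id} with $\tilde f=f$ and with $\tilde f=\cG_jf$. This yields
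\[
dQ(f)=\Big[\sum_j(P_jf,\cG_jf)-([M,b\cdot\nabla]f,f)-2(Mf,aV_\eps f)+2(Mf,F)\Big]dt+d\cM,
\]
where $d\cM=-\sum_j(P_jf,f)\,dW^j$. By \eqref{eq:coerc} and Lemmas \ref{lem:comm1} and \ref{lem:bad}, the square bracket is at most
\[
\big(C_2R-\tfrac12\gamma_0\Lambda\big)\|f\|_+^2+C_{\Lambda,R}\big(|f|_0^2+\beta^2\big),
\]
where $C_2$ does not depend on $\Lambda$. We choose $\Lambda=1+2C_2R/\gamma_0$ and obtain
\begin{equation}\label{eq:dQ}
dQ(f)\le C\big(Q(f)+\beta^2\big)dt+d\cM,\qquad d\jb\cM\le C\,Q(f)^2dt .
\end{equation}
Estimate \eqref{eq:mom} follows by localizing, applying It\^o's formula to $Q^{p/2}$, and using the Burkholder--Davis--Gundy and Gronwall inequalities.

For \eqref{eq:tail}, stop the process when $|f|_0$ reaches $2\varrho$. Until then, \eqref{eq:equivQ} gives $Q\le8\varrho^2$, so $\jb\cM_t\le C\varrho^4t$. If the level $2\varrho$ is reached by time $t$, then $Q$ has grown from at most $2\varrho^2$ to at least $4\varrho^2$. For small $t$, \eqref{eq:dQ} then forces $\cM$ to reach $\varrho^2$. The exponential martingale inequality gives \eqref{eq:tail}.
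\end{proof}

\subsection{Bounds for regular solutions}

We call a datum \emph{regular} if $\xi_0\in C^\infty(\bar D)$ and $\eps>0$. By Lemma \ref{lem:euler}, it has a maximal solution that is continuous in every $H^m$. We call this solution regular as well.

\begin{corollary}\label{cor:high}
Let $\xi$ be a regular solution with $|\xi_0|_s+|\Gamma|<R$. For $m\ge4$ and $p\ge2$,
\[
\E\sup_{t\le T\wedge\tau_R(\xi)}|\xi_t|_m^p\le C|\xi_0|_m^p .
\]
If $|\xi_0|_s+|\Gamma|\le\varrho$, then $\PP(\tau_{2\varrho}(\xi)\le t)\le e^{-c/t}$ for $0<t\le c$. Here $C=C(m,p,R,T,\sigma)$ and $c=c(s,\varrho,\sigma)$ do not depend on $\eps$.
\end{corollary}

\begin{proof}
Let $f=(\partial^\alpha\xi)_{|\alpha|\le m}$, so that $|f|_0=|\xi|_m$. By Leibniz' rule there are smooth matrices $C_j$ such that $\partial^\alpha L_j\xi=(\cG_jf)_\alpha$, and hence $\partial^\alpha L_j^2\xi=(\cG_j^2f)_\alpha$. Let $\Pi$ be the projection onto the component $\alpha=(m,0)$. By Lemma \ref{lem:prod}, $f$ solves \eqref{eq:lin} with
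\[
H=\Gamma y+G_\eps\xi,\qquad a=\partial_y\xi\;\Pi,\qquad|F|_0\lesssim|\xi|_4|f|_0 .
\]
Since $|H|_4+|a|_3\lesssim|\Gamma|+|\xi|_4$, Proposition \ref{prop:lin} applies with $\beta=0$. For the second claim, take $m=s$ and $\tau=1\wedge\tau_{2\varrho}(\xi)$.
\end{proof}

\section{Uniqueness and stability}\label{s:uniq}

Let $\xi$ and $\xi'$ be maximal solutions with data $(\xi_0,\Gamma,\eps)$ and $(\xi_0',\Gamma',\eps')$. Put
\[
\zeta=\xi-\xi',\qquad\mathfrak e=|\Gamma-\Gamma'|+|\eps^2-\eps'^2| .
\]
Then
\begin{equation}\label{eq:diff}
d\zeta+\big(U\cdot\nabla\zeta+\BS_\eps\zeta\cdot\nabla\xi'+S\big)dt+\sum_jL_j\zeta\circ dW^j=0,
\end{equation}
where $S=(\Gamma-\Gamma')\partial_x\xi'+(\BS_\eps-\BS_{\eps'})\xi'\cdot\nabla\xi'$.

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:stab}(i) and of uniqueness in Theorem \ref{thm:exist}]
Equation \eqref{eq:diff} is of the form \eqref{eq:lin} with $N=1$, $C_j=0$ and
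\[
b=U,\qquad a=\partial_y\xi',\qquad F=-\partial_yG_\eps\zeta\;\partial_x\xi'-S .
\]
On $[0,T\wedge\tau_R(\xi)\wedge\tau_R(\xi')]$, Lemma \ref{lem:BS} gives $|F|_0\le C_R(|\zeta|_0+\mathfrak e)$. So \eqref{eq:mom} proves the estimate. If the data coincide, then $\xi=\xi'$ on this interval for all $T$ and all large $R$. Hence the exit times coincide, and so do the lifetimes.
\end{proof}

\subsection{Stability of regular solutions}

\begin{lemma}\label{lem:Hs}
Let $\xi,\xi'$ be regular solutions with $|\xi_0|_s+|\Gamma|<R$ and $|\xi_0'|_s+|\Gamma'|<R$. Then
\begin{equation}\label{eq:Hs}
\E\sup_{t\le T\wedge\tau_R(\xi)\wedge\tau_R(\xi')}|\zeta_t|_s^2
\le C\Big[|\zeta_0|_s^2+(|\zeta_0|_0+\mathfrak e)^2|\xi_0'|_{s+1}^{2s}+\mathfrak e^2(1+|\xi_0'|_{s+3})^4\Big],
\end{equation}
where $C=C(s,R,T,\sigma)$.
\end{lemma}

\begin{proof}
We apply $\partial^\alpha$, $|\alpha|\le s$, to \eqref{eq:diff}, and use Lemma \ref{lem:prod} for both $\BS_\eps\xi\cdot\nabla\zeta$ and $\BS_\eps\zeta\cdot\nabla\xi'$. For $\alpha=(s,0)$ the two exceptional terms add up to
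\[
\partial_y\zeta\,V_\eps\partial_x^s\xi+\partial_y\xi'\,V_\eps\partial_x^s\zeta
=\partial_y\xi\,V_\eps\partial_x^s\zeta+\partial_y\zeta\,V_\eps\partial_x^s\xi' .
\]
The last term, and the terms $\BS_\eps\zeta\cdot\nabla\partial^\alpha\xi'$, are bounded in $L^2$ by $C|\zeta|_3|\xi'|_{s+1}$. Thus $f=(\partial^\alpha\zeta)_{|\alpha|\le s}$ solves \eqref{eq:lin} with $b=U$, $a=\partial_y\xi\;\Pi$ and
\[
|F|_0\le C_R\Big(|\zeta|_s+|\zeta|_3|\xi'|_{s+1}+\mathfrak e\,(1+|\xi'|_{s+3})^2\Big).
\]
Since $3\le s-1$, interpolation and Young's inequality give
\[
|\zeta|_3|\xi'|_{s+1}\lesssim|\zeta|_s^{1-1/s}|\zeta|_0^{1/s}|\xi'|_{s+1}\le|\zeta|_s+|\zeta|_0|\xi'|_{s+1}^s .
\]
We use \eqref{eq:mom} with $p=2$ and $\beta=C\big(|\zeta|_0|\xi'|_{s+1}^s+\mathfrak e(1+|\xi'|_{s+3})^2\big)$. The integral of $\beta^2$ is bounded by the Cauchy--Schwarz inequality, Theorem \ref{thm:stab}(i) with $p=4$, and Corollary \ref{cor:high}.
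\end{proof}

\begin{proposition}\label{prop:Cauchy}
Let $(\hat\xi_0,\hat\Gamma,\hat\eps)$ be any datum, and let $R,T>0$ and $\eta\in(0,1)$. This datum has an open neighbourhood $\cN(R,T,\eta)$ such that any two regular solutions $\xi,\tilde\xi$ with data in it satisfy
\begin{equation}\label{eq:Cauchy}
\PP\Big(\sup_{t\le T\wedge\tau_R(\xi)\wedge\tau_R(\tilde\xi)}|\xi_t-\tilde\xi_t|_s>\eta\Big)\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
We may assume $R>|\hat\xi_0|_s+|\hat\Gamma|$. Extend $\hat\xi_0$ to an element of $H^s(\T^2)$, discard the frequencies above $1/\delta$, and restrict to $D$. The resulting smooth function $\xi_0^\delta$ satisfies, as $\delta\to0$,
\[
|\xi_0^\delta-\hat\xi_0|_s\to0,\qquad|\xi_0^\delta-\hat\xi_0|_0=o(\delta^s),\qquad|\xi_0^\delta|_{s+1}=O(\delta^{-1}).
\]
Consider the right-hand side of \eqref{eq:Hs}, with $R+1$ in place of $R$, for the two data $(\hat\xi_0,\hat\Gamma,\hat\eps)$ and $(\xi_0^\delta,\hat\Gamma,\eps')$. It is less than $\eta^3/8$ if we first take $\delta$ small and then take $\eps'\in(0,1]$ close to $\hat\eps$. By continuity, this remains true when the first datum ranges over a small open neighbourhood $\cN$.

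Let $\xi'$ be the regular solution with datum $(\xi_0^\delta,\hat\Gamma,\eps')$, and let $\xi$ be a regular solution with datum in $\cN$. By Lemma \ref{lem:Hs} and Chebyshev's inequality, with probability at least $1-\eta/2$,
\[
|\xi-\xi'|_s\le\eta/2\quad\text{on }[0,T\wedge\tau_R(\xi)\wedge\tau_{R+1}(\xi')].
\]
On this event $\tau_{R+1}(\xi')>T\wedge\tau_R(\xi)$. The same argument applies to $\tilde\xi$, and \eqref{eq:Cauchy} follows from the triangle inequality.
\end{proof}

\section{Existence}\label{s:exist}

\begin{proof}[Proof of existence in Theorem \ref{thm:exist}]
Fix a datum. Choose regular data converging to it, such that the $n$-th and $(n+1)$-th both lie in $\cN(n,n,2^{-n})$. Let $\xi^n$ be the corresponding solutions. By the Borel--Cantelli lemma, almost surely for all large $n$,
\begin{equation}\label{eq:BC}
|\xi^n-\xi^{n+1}|_s\le2^{-n}\quad\text{on }[0,\,n\wedge\tau_n(\xi^n)\wedge\tau_n(\xi^{n+1})].
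\end{equation}
Put $\rho_n=n\wedge\tau_{n-1}(\xi^n)$, which is positive for large $n$. By \eqref{eq:BC}, $|\xi^{n+1}|_s$ cannot reach the value $n$ on $[0,\rho_n]$. So $\rho_{n+1}>\rho_n$, and the bound in \eqref{eq:BC} holds on $[0,\rho_n]$.

It follows that $\tau^*=\lim_n\rho_n$ exists almost surely and is a positive stopping time. Moreover, $\xi^n$ converges in $H^s$, locally uniformly on $[0,\tau^*)$, to a continuous adapted process $\xi$. If $\tau^*<\infty$, then $|\xi^n_{\rho_n}|_s=n-1$ for large $n$. Hence $|\xi_{\rho_n}|_s\ge n-2$, which is the required blow-up property.

For any $R$ and $T$, the interval $[0,T\wedge\tau_R(\xi)]$ is a compact subset of $[0,\tau^*)$. By Lemma \ref{lem:BS}, the integrands $U^n\cdot\nabla\xi^n$, $L_j\xi^n$ and $L_j^2\xi^n$ converge in $L^2$, uniformly on this interval, almost surely. The stochastic integrals therefore converge in probability, and $\xi$ is a maximal solution.

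Suppose finally that $|\xi_0|_s+|\Gamma|\le\varrho$. For large $n$, Corollary \ref{cor:high} gives $\PP(\tau_{5\varrho/2}(\xi^n)\le t)\le e^{-c/t}$. On the event $\{\tau_{3\varrho}(\xi)\le t\}$ we have $\tau_{5\varrho/2}(\xi^n)\le t$ for all large $n$. Fatou's lemma gives \eqref{eq:life}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(ii)]
By uniqueness, every maximal solution is an almost sure, locally uniform limit of regular solutions with convergent data. By Fatou's lemma, \eqref{eq:Cauchy} therefore holds for all maximal solutions with data in $\cN(R+1,T,\eta)$. Using this with $R+1$ in place of $R$, we find that $|\xi^n-\xi|_s\to0$ in probability, uniformly on $[0,T\wedge\tau_R(\xi)\wedge\tau_{R+1}(\xi^n)]$. Whenever this difference stays below one, $\tau_{R+1}(\xi^n)>T\wedge\tau_R(\xi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
We may take $R$ large. By Lemma \ref{lem:equiv}, $\xi^\eps$ has the datum $(\partial_yu_0-\eps^2\partial_xv_0,\Gamma,\eps)$, with $\Gamma$ independent of $\eps$. The claims about $\xi^\eps$ follow from Theorem \ref{thm:stab}. By Lemma \ref{lem:BS}, the operators $\BS_\eps:H^s\to H^{s-1}$ are uniformly bounded and converge to $\BS_0$ on a dense set. So they converge uniformly on compact sets, which gives the claim about $U^\eps$.
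\end{proof}

\section{Well-posedness of the Prandtl system}\label{s:Pr}

In this section we assume \eqref{eq:NDP}. Together, the noise and the vertical viscosity act like a horizontal dissipation $|D_x|$. This dissipation is stronger by a logarithm on bounded vertical frequencies, and the logarithm is what allows large data.

\subsection{A modified energy}

Let $A=-\partial_y^2$ on $L^2(0,\infty)$, with the Dirichlet condition. For $k\in\Z^d$ put $\kappa=\max(|k|,1)$, and denote the corresponding multiplier in $x$ by the same letter. Now $|\cdot|_0$ is the unweighted $L^2$ norm, and $f_k$ are the coefficients of $f$ in the orthonormal Fourier basis in $x$. We write $L_j=\sigma_j\cdot\nabla_x$. The map
\[
\cI w=(1+y)\,\kappa^\mu w
\]
commutes with $L_j$. For $i=0,1,2$, it is an isomorphism from $X_i$ onto the domain $Y_i$ of $(\kappa+A)^{i/2}$.

For a constant $b\ge1$ to be chosen, set
\[
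N_k=\kappa+\int_1^{b\kappa}\lambda(\lambda+A)^{-1}d\lambda,\qquad(Nf)_k=N_kf_k,
\]
and define
\[
\cQ(f)=((N+A)f,f),\qquad
\cD(f)=|\kappa f|_0^2+|Af|_0^2+\gamma\sum_k\kappa^2\Big(\log\Big(\frac{\kappa+A}{1+A}\Big)f_k,f_k\Big).
\]
Since $\kappa\le N_k\le(1+b)\kappa$, the form $\cQ$ is equivalent to the squared norm of $Y_1$, and
\begin{equation}\label{eq:NA}
|(N+A)f|_0^2+\|f\|_{Y_2}^2\lesssim_b\cD(f).
\end{equation}
In the next three lemmas, $f\in Y_2$ has finitely many horizontal modes. The $j$-th noise contributes to the It\^o drift of $\cQ(f)$ the quantity
\[
\mathcal S_j(f)=((N+A)f,L_j^2f)+\cQ(L_jf)=\frac12\frac{d^2}{d\theta^2}\Big|_{\theta=0}\cQ(e^{-\theta L_j}f).
\]

\begin{lemma}\label{lem:P1}
There is $b$, depending only on $\sigma$, such that
\[
-2((N+A)f,Af)+\sum_j\mathcal S_j(f)\le-\cD(f)+|f|_0^2 .
\]
\end{lemma}

\begin{proof}
We argue mode by mode. For $k=0$ the noise vanishes and the claim is clear. Let $k\ne0$, and put $h_j(y)=k\cdot\sigma_j(y)$. Then
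\[
e^{i\theta h_j}Ae^{-i\theta h_j}=A+\theta A_j+\theta^2(h_j')^2,\qquad A_j=i(2h_j'\partial_y+h_j'').
\]
Hence the form $(Af_k,f_k)$ contributes $\sum_j|h_j'f_k|_0^2\le C\kappa^2|f_k|_0^2$ to $\sum_j\mathcal S_j$. The form $\kappa|f_k|_0^2$ contributes nothing.

Let $R_\lambda=(\lambda+A)^{-1}$. Expanding the resolvent to second order in $\theta$, we see that the form $\lambda(R_\lambda f_k,f_k)$ contributes
\begin{multline*}
\sum_j\Big[\lambda\big(R_\lambda A_jR_\lambda f_k,A_jR_\lambda f_k\big)-\lambda|h_j'R_\lambda f_k|_0^2\Big]\\
\le C\kappa^2\big((1+A)R_\lambda^2f_k,f_k\big)-\gamma\kappa^2\lambda\big(R_\lambda^2f_k,f_k\big).
\end{multline*}
Here we used $0\le\lambda R_\lambda\le1$ and \eqref{eq:NDP}. By the spectral theorem,
\[
\int_1^{b\kappa}(1+A)R_\lambda^2\,d\lambda\le1,\qquad
\int_1^{b\kappa}\lambda R_\lambda^2\,d\lambda\ge\log\frac{b\kappa+A}{1+A}-1 .
\]
So, on the mode $k$, the left-hand side of the claim is bounded above by the quadratic form of
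\[
-2A^2-\gamma\kappa^2\log\frac{\kappa+A}{1+A}
-\kappa^2\Big(\frac{2A}\kappa+\gamma\log\frac{b+A/\kappa}{1+A/\kappa}-C_3\Big),
\]
where $C_3$ does not depend on $b$. The infimum of $2t+\gamma\log\frac{b+t}{1+t}$ over $t\ge0$ tends to infinity with $b$. We choose $b$ so that it exceeds $C_3+1$.
\end{proof}

We fix this value of $b$.

\begin{lemma}\label{lem:P2}
Let $a=\sum_pa_p(y)e^{ip\cdot x}$ be an $\R^d$-valued trigonometric polynomial with bounded Lipschitz coefficients. Then
\[
|((N+A)f,(a\cdot\nabla_x)f)|\le C_a\,\cQ(f)^{1/2}\cD(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Integrating by parts in $y$ and then in $x$ gives
\[
|(Af,(a\cdot\nabla_x)f)|\le C_a|\partial_yf|_0\big(|\partial_yf|_0+|\kappa f|_0\big).
\]
For the other part, write
\[
2(Nf,(a\cdot\nabla_x)f)=([N,a\cdot\nabla_x]f,f)-(Nf,f\Div_xa).
\]
The last term is bounded using \eqref{eq:NA}.

The kernel of $\lambda R_\lambda$ lies between $0$ and $\frac12\sqrt\lambda\,e^{-\sqrt\lambda|y-y'|}$. By Schur's test, $[\lambda R_\lambda,a_p]$ has norm at most $C_a\lambda^{-1/2}$. Integrating in $\lambda$, we find that $[N_k,a_p]$ has norm at most $C_a\kappa^{1/2}$. Also, $N_{k+p}-N_k$ has norm at most $(1+b)|p|$. The block of $[N,a\cdot\nabla_x]$ from the mode $k$ to the mode $k+p$ is $ik\cdot(N_{k+p}a_p-a_pN_k)$, so its norm is at most $C_a\kappa^{3/2}$. Only finitely many $p$ occur. Therefore
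\[
|([N,a\cdot\nabla_x]f,f)|\le C_a|\kappa^{1/2}f|_0|\kappa f|_0,
\]
which completes the proof.
\end{proof}

\begin{lemma}\label{lem:P3}
For every $\eta>0$ there is $C_\eta$ such that
\[
\sup_{y\ge0}\big|v[\cI^{-1}f](\cdot,y)\big|^2_{H^\mu(\T^d)}\le\eta\,\cD(f)+C_\eta|f|_0^2 .
\]
\end{lemma}

\begin{proof}
Let $Jh(y)=\int_0^y(1+y')^{-1}h(y')\,dy'$. The left-hand side is at most $C\sum_k\kappa^2|Jf_k|^2_{L^\infty}$. By the Arzel\`a--Ascoli theorem, $J$ is compact from $L^2(0,\infty)$ to $C([0,\infty])$. Since $(1+A)^{-1/2}$ is bounded and injective, the usual weak compactness argument gives, for each $\eta'>0$,
\[
|Jh|^2_{L^\infty}\le\eta'|h|_0^2+C_{\eta'}\big((1+A)^{-1}h,h\big).
\]
By concavity of the logarithm,
\[
\log\frac{\kappa+A}{1+A}=\log\Big(1+\frac{\kappa-1}{1+A}\Big)\ge(\log\kappa)(1+A)^{-1}.
\]
So the modes with $\gamma\eta'\log\kappa\ge C_{\eta'}$ contribute at most $C\eta'\cD(f)$. The finitely many remaining modes contribute at most a constant times $|f|_0^2$.
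\end{proof}

\subsection{The linear problem}

Let $w^\circ$ be a trigonometric polynomial in $x$ with coefficients in $C_c^\infty(0,\infty)$. Such functions are dense in $X_1$. Put $u^\circ=\bar u+w^\circ$ and consider
\begin{equation}\label{eq:Plin}
dw+\big(B(u^\circ,w)-\partial_y^2w\big)dt+\sum_jL_jw\circ dW^j=F\,dt .
\end{equation}
We use the notation $\cE_t(w)=\sup_{t'\le t}\|w_{t'}\|_{X_1}+\|w\|_{L^2(0,t;X_2)}$.

\begin{proposition}\label{prop:Plin}
There are $C_0$, independent of $u^\circ$, and $T=T(u^\circ)>0$ with the following properties. Let $w_0\in X_1$ and $F\in L^2(\Omega\times(0,T);X_0)$. Then \eqref{eq:Plin} has a solution in $L^2(\Omega\times(0,T);X_2)$ starting from $w_0$. If $\tau\le T$ is a stopping time, then every solution on $[0,\tau]$ with $\E\int_0^\tau\|w\|_{X_2}^2dt<\infty$ is continuous in $X_1$ and satisfies
\begin{equation}\label{eq:MR}
\E\,\cE_\tau(w)^2\le C_0\Big(\|w_0\|_{X_1}^2+\E\int_0^\tau\|F\|_{X_0}^2\,dt\Big).
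\end{equation}
\end{proposition}

\begin{proof}
In terms of $f=\cI w$ the equation reads
\[
df+(Af+\cB f)\,dt+\sum_jL_jf\circ dW^j=\cI F\,dt,
\]
where
\[
\cB f=(u^\circ\cdot\nabla_x)f+\cI\big(v[\cI^{-1}f]\,\partial_yu^\circ\big)+\mathcal Rf .
\]
The operator $\mathcal R$ comes from commuting $1+y$ with $\partial_y^2$, and $\kappa^\mu$ with $u^\circ\cdot\nabla_x$. It satisfies $|\mathcal Rf|_0\le C(u^\circ)(|f|_0+|\partial_yf|_0)$. The middle term is bounded in $L^2$ by $C(u^\circ)\sup_y|v|_{H^\mu}$. In particular, $\cB$ is bounded from $Y_2$ to $Y_0$. For $f$ with finitely many modes, \eqref{eq:NA} and Lemmas \ref{lem:P2} and \ref{lem:P3} give
\begin{equation}\label{eq:Bsmall}
2|((N+A)f,\cB f)|\le\tfrac14\cD(f)+C(u^\circ)\cQ(f).
\end{equation}

Let $P$ be the projection onto a finite symmetric set of modes. Suppose that $f=Pf$ solves
\begin{equation}\label{eq:Gal}
df+(Af+P\cB f)\,dt+\sum_jL_jf\circ dW^j=G\,dt .
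\end{equation}
On the range of $P$, the operators $L_j$ are bounded on $Y_1$, and $P\cB$ is bounded from $Y_1$ to $Y_0$. The variational theory in the triple $Y_2\subset Y_1\subset Y_0$ therefore gives a unique solution of \eqref{eq:Gal} and justifies It\^o's formula for $\cQ(f)$; see \cite[Chapter 4]{LR15}. Lemma \ref{lem:P1}, \eqref{eq:NA} and \eqref{eq:Bsmall} yield
\[
d\cQ(f)+\tfrac12\cD(f)\,dt\le C^\circ\cQ(f)\,dt+C|G|_0^2\,dt+d\cM .
\]
By Lemma \ref{lem:P2} with $a=\sigma_j$, the local martingale $\cM$ satisfies $d\jb\cM\le C\cQ(f)\cD(f)\,dt$. Only the constant $C^\circ$ depends on $u^\circ$. Take $T=1/C^\circ$ and multiply by $e^{-C^\circ t}$. Taking expectations bounds $\E\int_0^\tau\cD(f)\,dt$. The Burkholder--Davis--Gundy inequality then gives
\begin{equation}\label{eq:GalEst}
\E\sup_{t\le\tau}\cQ(f)+\E\int_0^\tau\cD(f)\,dt\le C\Big(\cQ(f_0)+\E\int_0^\tau|G|_0^2\,dt\Big),
\end{equation}
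with $C$ independent of $u^\circ$ and $P$. Here $f_0$ is the initial value.

Let $P_n$ project onto $|k|\le n$. The solutions of \eqref{eq:Gal} with $P=P_n$, $G=P_n\cI F$ and initial value $P_n\cI w_0$ are bounded in $L^2(\Omega\times(0,T);Y_2)$. By linearity, any weak limit solves the equation.

Conversely, let $f$ be any solution on $[0,\tau]$ with $\E\int_0^\tau\|f\|_{Y_2}^2dt<\infty$. Then $Pf$ solves \eqref{eq:Gal} with
\[
G=P\cI F+P\cB Pf-P\cB f .
\]
For $P=P_n-P_m$ with $n>m$, this source tends to zero in $L^2(\Omega;L^2(0,\tau;Y_0))$ as $m\to\infty$. By \eqref{eq:GalEst}, the sequence $P_nf$ is Cauchy in $L^2(\Omega;C([0,\tau];Y_1))$, so $f$ is continuous in $Y_1$. For $P=P_n$ the source tends to $\cI F$, and \eqref{eq:GalEst} gives \eqref{eq:MR} in the limit.
\end{proof}

\subsection{The fixed point argument}

\begin{proof}[Proof of Theorem \ref{thm:Pr}]
The space $H^\mu(\T^d)$ is an algebra, and $(1+y)^{-1}\in L^2(0,\infty)$. Hence
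\[
\sup_y|\tilde w|_{H^\mu}\lesssim\|\partial_y\tilde w\|_\mu,\qquad\sup_y|v[w]|_{H^\mu}\lesssim\|w\|_{\mu+1},
\]
and consequently
\begin{equation}\label{eq:bil}
\|B(\tilde w,w)\|_{X_0}\le C\|\tilde w\|_{X_1}\|w\|_{X_2}.
\end{equation}
Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, equal to one on $[0,1]$ and to zero on $[2,\infty)$. For $\delta>0$ and $w^\circ$ as above, put
\[
\nu_t(w)=\sup_{t'\le t}\|w_{t'}-w^\circ\|_{X_1}+\|w\|_{L^2(0,t;X_2)},\qquad\chi_t(w)=\chi\big(\nu_t(w)/\delta\big),
\]
\[
F(w)=\bar u''-\chi_t(w)\,B(w-w^\circ,w).
\]
We claim that, path by path,
\begin{equation}\label{eq:Lip}
\|F(w)-F(\tilde w)\|_{L^2(0,t;X_0)}\le C_4\,\delta\,\cE_t(w-\tilde w),
\end{equation}
with $C_4$ independent of $w^\circ$ and $\delta$. By symmetry, we may assume that $\nu(\tilde w)$ reaches $2\delta$ no earlier than $\nu(w)$. Write
\begin{align*}
F(\tilde w)-F(w)={}&\big(\chi_t(w)-\chi_t(\tilde w)\big)B(\tilde w-w^\circ,\tilde w)\\
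&+\chi_t(w)\big[B(w-\tilde w,w)+B(\tilde w-w^\circ,w-\tilde w)\big].
\end{align*}
The first term vanishes unless $\nu_t(\tilde w)\le2\delta$. The second vanishes unless both $\nu_t(w)$ and $\nu_t(\tilde w)$ are at most $2\delta$. Since $|\nu_t(w)-\nu_t(\tilde w)|\le\cE_t(w-\tilde w)$, estimate \eqref{eq:Lip} follows from \eqref{eq:bil}. We fix $\delta$ so that $C_0C_4^2\delta^2\le\frac14$. This choice does not depend on $w^\circ$.

\emph{Existence and stability.} Choose $w^\circ$ with $\|w_0-w^\circ\|_{X_1}\le\delta/4$, and let $T=T(u^\circ)$. Consider the Banach space of adapted processes, continuous in $X_1$, with norm $(\E\,\cE_T(w)^2)^{1/2}$. By Proposition \ref{prop:Plin} and \eqref{eq:Lip}, the map sending $w$ to the solution of \eqref{eq:Plin} with source $F(w)$ and initial value $w_0$ is a contraction on this space. Its fixed point $w$ solves \eqref{eq:w} as long as $\nu_t(w)\le\delta$. Since $\nu_t(w)$ is continuous and $\nu_0(w)\le\delta/4$, the stopping time
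\[
\tau=T\wedge\inf\{t:\nu_t(w)\ge\delta/2\}
\]
is positive. This proves (i).

Let $w^n$ be the fixed point with initial value $w_0^n$ and the same $w^\circ$. Put $\tau^n=T\wedge\inf\{t:\nu_t(w^n)\ge\delta\}$. By \eqref{eq:MR} and \eqref{eq:Lip},
\[
\E\,\cE_T(w^n-w)^2\le2C_0\|w_0^n-w_0\|_{X_1}^2 .
\]
Moreover, $\tau^n\ge\tau$ whenever $\cE_T(w^n-w)<\delta/2$. This proves (iii).

\emph{Uniqueness.} Let $w$ and $\tilde w$ be local solutions on $[0,\tau]$ with the same initial value. Put $\tau_0=\tau\wedge\inf\{t:w_t\ne\tilde w_t\}$, and suppose that $\PP(\tau_0<\tau)>0$. Since $X_1$ is separable, there is $w^\circ$ such that the event
\[
\Omega_0=\{\tau_0<\tau,\ \|w_{\tau_0}-w^\circ\|_{X_1}<\delta/2\}\in\mathcal F_{\tau_0}
\]
has positive probability. Move the origin of time to $\tau_0$, shifting the filtration and the Brownian motions accordingly. On $\Omega_0$, let $\tau_1>0$ be the minimum of $T(u^\circ)$, $\tau-\tau_0$, and the first time at which $\nu(w)$ or $\nu(\tilde w)$ reaches $\delta$. Off $\Omega_0$, let $\tau_1=0$.

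On $[0,\tau_1]$, the difference $w-\tilde w$ solves \eqref{eq:Plin} with zero initial value and source $F(w)-F(\tilde w)$. Also $\cE_{\tau_1}(w-\tilde w)\le2\delta$. By \eqref{eq:MR} and \eqref{eq:Lip},
\[
\E\,\cE_{\tau_1}(w-\tilde w)^2\le\tfrac14\,\E\,\cE_{\tau_1}(w-\tilde w)^2 .
\]
So $w=\tilde w$ on $[0,\tau_1]$. This contradicts the definition of $\tau_0$ and proves (ii).
\end{proof}

\appendix

\section{Smooth solutions for positive aspect ratio}

The following fact is classical. We include the argument because most references work on the torus.

\begin{lemma}\label{lem:euler}
If $\eps>0$ and $\xi_0\in C^\infty(\bar D)$, then \eqref{eq:vort} has a maximal solution that is continuous in every $H^m$ on $[0,\tau^*)$.
\end{lemma}

\begin{proof}
The equation $d\Phi=\sum_j\sigma_j(\Phi)\circ dW^j$ generates a flow of smooth diffeomorphisms of $\T^2$, and all spatial derivatives of $\Phi_t$ and $\Phi_t^{-1}$ are continuous in time \cite[Chapter 4]{Kun90}. Since the $\sigma_j$ are admissible, the flow preserves area and leaves $\bar D$ invariant. For a fixed path, consider
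\[
\partial_t\theta+b_t[\theta]\cdot\nabla\theta=0,\qquad\theta_0=\xi_0,\qquad
b_t[\theta]=(D\Phi_t)^{-1}\big[(\Gamma,0)+\BS_\eps(\theta\circ\Phi_t^{-1})\big]\circ\Phi_t .
\]
The field $b_t[\theta]$ is admissible. Since $\eps>0$, elliptic regularity shows that the affine map $b_t$ is bounded from $H^m$ to $H^{m+1}$, locally uniformly in $t$.

Define smooth iterates by $\theta^0=\xi_0$ and $\partial_t\theta^{n+1}+b_t[\theta^n]\cdot\nabla\theta^{n+1}=0$, with initial value $\xi_0$. For $m\ge3$, Moser's inequality gives
\[
\frac d{dt}|\theta^{n+1}|_m\lesssim(1+|\theta^n|_3)|\theta^{n+1}|_m+(1+|\theta^n|_m)|\theta^{n+1}|_3 .
\]
The iterates are thus bounded in every $H^m$ on an interval determined by $|\xi_0|_3$, $\Gamma$, $\eps$ and bounds on $\Phi$. The $L^2$ estimate for differences shows that they converge there, and that the limit is the unique smooth solution. The same estimates continue the solution for as long as $|\theta|_3$ stays bounded. The construction on $[0,t]$ uses only $\Phi|_{[0,t]}$ and is measurable, so $\theta$ is adapted and its lifetime is a stopping time. By the It\^o--Wentzell formula, $\xi_t=\theta_t\circ\Phi_t^{-1}$ solves \eqref{eq:vort}.
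\end{proof}

\end{document}
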